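# Critical percolation clusters of a prescribed size in high dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** Hara and Slade conjectured that, above six dimensions, the critical percolation cluster conditioned to have exactly $n$ vertices converges to integrated super-Brownian excursion (ISE). Recent work gives the scaling limit when the cluster is conditioned to have at least $n$ vertices. We prove the conjecture in its original exact-size form, for the nearest-neighbour model with $d\ge 11$ and for sufficiently spread-out models with $d>6$. We also prove that $\mathbb P(|K|=n)\sim \mathrm{const}\cdot n^{-3/2}$, with matching asymptotics for all finite differences. The main step is non-perturbative: on any bounded-degree graph, the mean-field bound on the susceptibility implies that the cluster-size generating function continues analytically across the unit circle at every point except $z=1$, into a domain with a wedge at $1$.

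## 1. Introduction

### 1.1 Setting

Let $\mathbb Z^d_L$ be the graph on $\mathbb Z^d$ in which $x$ and $y$ are adjacent if $0<\|x-y\|_1\le L$. Consider critical bond percolation. Let $K$ be the cluster of the origin, viewed as a graph with $|K|$ vertices, and put
$$P_n=\mathbb P(|K|=n),\qquad \nabla P_n=P_n-P_{n+1}.$$
We consider two families of lattices:

* **(I)** $L=1$ and $d\ge 11$.
* **(II)** $d\ge d_0$, or $d>6$ and $L\ge L_0$, where $d_0$ and $L_0$ are the constants of [BH].

Let $d_\#$ be either the graph (chemical) distance or the effective resistance on $K$. For constants $\mathsf D,\mathsf D_\#>0$, put $\Phi_n(x)=x/(\mathsf Dn^{1/4})$ and
$$\mathbf X_n(K)=\Big(\frac1n\sum_{x\in K}\delta_{\Phi_n(x)},\ \Phi_n(K)\Big),\qquad 
\mathbf Y_n(K)=\Big(K,\ \frac{d_\#}{\mathsf D_\#\sqrt n},\ \frac1n\sum_{x\in K}\delta_x,\ \Phi_n,\ 0\Big).$$
We use the same notation for any finite connected subgraph containing $0$.

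For objects like $\mathbf X_n$ we use the sum of the Prokhorov and Hausdorff distances. For objects like $\mathbf Y_n$ we use the rooted Gromov–Hausdorff–Prokhorov-function (GHPf) distance of [BH]. This is the infimum, over isometric embeddings into a common space $Z$, of the sum of four terms: the Hausdorff distance, the Prokhorov distance, the distance between the roots, and the Hausdorff distance in $Z\times\mathbb R^d$ between the graphs of the two maps.

Let $(\mathcal T,d_{\mathcal T},\nu,\Phi,o)$ be Aldous's continuum random tree of mass one, coded by twice the normalised Brownian excursion, with its standard Brownian embedding $\Phi$ in $\mathbb R^d$. ISE is the random measure $\mathcal I=\Phi_*\nu$. For $t>0$ put
$$\mathbf X^t=\big(t\,(t^{1/4}\Phi)_*\nu,\ t^{1/4}\Phi(\mathcal T)\big),\qquad \mathbf Y^t=(\mathcal T,t^{1/2}d_{\mathcal T},t\nu,t^{1/4}\Phi,o).$$

### 1.2 Previous results

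**Exact size.** Hara and Slade [HS] treated the nearest-neighbour model in sufficiently high, unspecified, dimension. They proved that $P_n=\mathrm{const}\cdot n^{-3/2}(1+O(n^{-\epsilon}))$ for every $\epsilon<1/2$. They also proved that, given $|K|=n$, the first two moment measures of the rescaled cluster converge to those of ISE, with the same rate for the Fourier transforms. They conjectured that the rescaled cluster given $|K|=n$ converges in law to ISE for all $d>6$. They explain that their method reaches neither all moments in any fixed dimension nor dimensions close to $6$, even for spread-out models.

**Size at least $n$.** The triangle condition gives $\mathbb P(|K|\ge n)\asymp n^{-1/2}$ [BA]. The scaling limit under this conditioning was obtained in 2026. Case (II) is due to Blanc-Renaudie and Hutchcroft [BH, Theorems 1.6 and 6.1]. Case (I) is due to Cabezas, Croydon, Fribergh and Kawamoto [CCFK, Theorems 1.1 and 1.3], building on Chatterjee, Chinmay, Hanson and Sosoe [CCHS]. Parametrised by volume, and with the canonical measure of super-Brownian motion decomposed according to its total mass, these results read as follows.

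**Theorem A** ([BH], [CCFK]). *Let $\mathsf W$ be independent of the embedded tree, with $\mathbb P(\mathsf W>t)=t^{-1/2}$ for $t\ge1$. In cases (I) and (II) there are $\mathsf A,\mathsf D>0$ such that $\mathbb P(|K|\ge n)\sim \mathsf An^{-1/2}$ and, given $|K|\ge n$, $\mathbf X_n(K)\Rightarrow\mathbf X^{\mathsf W}$. In case (II) there is also $\mathsf D_\#>0$ such that, given $|K|\ge n$, $\mathbf Y_n(K)\Rightarrow \mathbf Y^{\mathsf W}$.*

Theorem A yields ISE through an iterated limit: condition on $n\le |K|\le(1+\alpha)n$, let $n\to\infty$, and then let $\alpha\to0$. See [CCF, Corollaries 1.5 and 3.1]. It gives no information on the event $\{|K|=n\}$, whose conditional probability tends to zero.

**Regularity in $n$.** Pattern theorems give ratio limit theorems for $P_n$ [Ma, HK]. The best quantitative form I know at criticality is due to Cerf [Ce, Theorem 15.8]: $P_{n+1}/P_n=1+O(\sqrt{\log n/n})$ unless $P_n$ is smaller than a prescribed power of $n$. This compares sizes up to about $\sqrt n$ apart. To use Theorem A, one must compare sizes $\alpha n$ apart.

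### 1.3 New results

**Theorem 1.** *In cases (I) and (II), with the constants of Theorem A, the following hold as $n\to\infty$.*

*(a) $P_n\sim\frac{\mathsf A}2n^{-3/2}$. More generally, for every $j\ge0$,*
$$\nabla^jP_n\sim \mathsf A\,\frac{\Gamma(j+3/2)}{\Gamma(1/2)}\,n^{-3/2-j}.\tag{1.1}$$
*In particular, $P_n$ is eventually decreasing and convex, and $P_{n+1}/P_n=1-\frac{3+o(1)}{2n}$.*

*(b) Given $|K|=n$, we have $\mathbf X_n(K)\Rightarrow\mathbf X^1=(\mathcal I,\operatorname{supp}\mathcal I)$.*

*(c) For every $j\ge1$ and $\mathbf k_1,\dots,\mathbf k_j\in\mathbb R^d$,*
$$\sum_{x_1,\dots,x_j}\mathbb P(x_1,\dots,x_j\in K,\ |K|=n)\prod_{l=1}^je^{i\mathbf k_l\cdot\Phi_n(x_l)}
=\frac{\mathsf A}2n^{j-3/2}\Big(\mathbb E\prod_{l=1}^j\hat{\mathcal I}(\mathbf k_l)+o(1)\Big).$$

*(d) In case (II), given $|K|=n$, we have $\mathbf Y_n(K)\Rightarrow\mathbf Y^1$, for both the chemical and the resistance metric.*

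Part (b) proves the conjecture as stated in [HS] for these lattices. Part (c) extends the asymptotics of [HS, Theorems 1.1 and 1.2] from $j\le2$ and very large $d$ to all $j$ and all these lattices. To my knowledge, (b), (d), the cases $j\ge3$ of (c) and the cases $j\ge1$ of (a) were not known in any dimension.

There are two limitations. We obtain no rate of convergence, so the error terms of [HS] are not superseded. Also, the nearest-neighbour model with $7\le d\le10$ is not covered, because our inputs are not available there.

The core of the proof uses neither the lace expansion nor Euclidean geometry. Let $G=(V,E)$ be a connected simple graph with degrees at most $\Delta$ and root $o$. Write $K_v$ for the cluster of $v$, and $K=K_o$. Fix $p\in(0,1)$, put $P_n=\mathbb P_p(|K|=n)$, and assume that
$$\sup_{v\in V}\mathbb E_{p-\epsilon}|K_v|\le\Lambda/\epsilon\qquad\text{for all }\epsilon\in(0,p).\tag{H}$$
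At $p=p_c$ this says that the exponent $\gamma$ equals $1$. It holds on unimodular transitive graphs satisfying the triangle condition [AN, Hu].

**Theorem 2.** *Assume (H). There are positive constants $c,C,C_j$, depending only on $\Delta,p,\Lambda$ (and $j$), such that the following hold.*

*(a) The function $g(w)=\mathbb E_p[1-e^{w|K|}]$, defined for $\operatorname{Re}w<0$, continues analytically to a neighbourhood of*
$$\{w\ne0:\ |\operatorname{Im}w|\le\pi,\ \operatorname{Re}w\le c|\operatorname{Im}w|\},$$
*and $|g(w)|\le C|w|^{1/2}$ on this set.*

*(b) $|\nabla^jP_n|\le C_jn^{-3/2-j}$ for all $j\ge0$ and $n\ge1$.*

*(c) If $\mathbb P_p(|K|\ge n)\sim\mathsf An^{-1/2}$ with $\mathsf A>0$, then (1.1) holds.*

*(d) If $G$ is infinite and transitive and $p=p_c$, then $P_n\asymp n^{-3/2}$, and hence $P_{n+1}/P_n=1+O(1/n)$.*

Part (d) says that $\gamma=1$ implies the pointwise form of $\delta=2$.

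### 1.4 Method and other inputs

We show that, at every scale $m$, a cluster of size $km$ carries order $k$ dangling ends of size about $m$, except with probability $Cm^{-1/2}e^{-ck}$. These ends can be switched on and off independently. This makes $e^{i\theta|K|}$ cancel when $|\theta|\approx1/m$. The switching does not change a slightly enlarged cluster $K^*$, so $K^*$ retains almost no information about the exact value of $|K|$.

Switching patterns of bounded size goes back to Kesten [Ke], and was used for clusters in [Ma, HK, Ce]. Conditioning to expose independent summands is a classical route to local limit theorems; see [DT]. The contour integrals are those of singularity analysis [FO]. The main new ingredient is Proposition 4, a pattern theorem that is uniform over all scales.

Besides Theorem A, the BK inequality [BK] and the tree-graph inequality [AN], we use the following published results.

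* On an infinite transitive graph, $\mathbb E_{p_c}[1-e^{-h|K|}]\ge c\sqrt h$ for small $h>0$ [AB, AV]. This is used only for Theorem 2(d).
* In cases (I) and (II), the critical two-point function is comparable to $|x|^{2-d}$ [HHS, Ha, FH]. Hence the triangle condition holds, and so does (H) [AN].
* In cases (I) and (II), Kozma and Nachmias [KN1, KN2] proved the following. For $p_c$-percolation on any subgraph of the lattice, any vertex $v$ and any $t>0$,
$$\mathbb P\Big(\max_{x\in K_v}d_{\rm chem}(v,x)>t\Big)\le \frac Ct,\qquad \mathbb P\Big(\max_{x\in K_v}|x-v|>t\Big)\le \frac C{t^2}.\tag{1.2}$$
The first bound is proved in [KN1] uniformly over subgraphs. The second passes to subgraphs by monotonicity.

From now on we assume (H). Unless stated otherwise, constants depend only on $\Delta,p,\Lambda$, and $c,C$ may change from line to line.

## 2. Two standard estimates

Put $\epsilon_0=\min(p,1-p)/4$ and $\lambda=1/(4\Lambda^2)$.

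**Lemma 3.** *For percolation on any subgraph of $G$, any vertex $v$, any real $x>0$, $0\le s\le\epsilon_0$ and $0<\epsilon\le\epsilon_0$,*
$$\mathbb P_{p+s}(|K_v|\ge x)\le C(x^{-1/2}+s),\qquad \mathbb E_{p+s}[|K_v|\wedge x]\le C(x^{1/2}+sx),\tag{2.1}$$
$$\mathbb E_{p-\epsilon}\big[e^{2\lambda\epsilon^2|K_v|}-1\big]\le\epsilon/\Lambda.\tag{2.2}$$
*In particular, clusters at parameter $p$ are almost surely finite.*

*Proof.* By monotonicity it suffices to consider $G$ itself.

For (2.1) we use the entropy argument of [DM, Hu]. Let $t=\max(s,x^{-1/2})$. We may assume $t\le\epsilon_0$. Explore $K_v$ one edge at a time until it is exhausted or $\lceil x\rceil$ vertices are found. At parameter $p-t$, the expected number of queries is at most $\Delta\Lambda/t$. By the chain rule, the relative entropy of the law of the exploration at $p-t$ with respect to its law at $p+t$ is at most $Ct^2\cdot\Delta\Lambda/t\le Ct$.

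Relative entropy dominates $\sum(\sqrt{\mathbb P}-\sqrt{\mathbb Q})^2$. Therefore
$$\mathbb P_{p+t}(|K_v|\ge x)\le2\,\mathbb P_{p-t}(|K_v|\ge x)+Ct\le\frac{2\Lambda}{tx}+Ct\le Ct.$$
This is the first bound. The second follows by integration.

For (2.2), put $\chi=\Lambda/\epsilon$. The tree-graph inequality gives $\mathbb E_{p-\epsilon}|K_v|^j\le(2j-3)!!\,\chi^{2j-1}$ for $j\ge1$. Now use $2\lambda\epsilon^2=1/(2\chi^2)$ and $\sum_{j\ge1}(2j-3)!!/(2^jj!)=1$. ∎

## 3. A pattern theorem at every scale

### 3.1 Buds

Give the edges independent uniform labels $U_e\in[0,1]$. For $p^-<p<p^+=p+s$, let $\omega^-\subset\omega\subset\omega^+$ be the sets of edges with labels at most $p^-$, $p$ and $p^+$ respectively. Let $K$ and $K^+$ be the clusters of $o$ in $\omega$ and $\omega^+$. The clusters of $\omega^-$ are called *blobs*.

We will choose constants $\delta,\kappa\in(0,1)$ and $1<M_0<M$. A *scheme* is a choice of parameters of one of the following two kinds.

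* **Mesoscopic:** $0<\epsilon\le\epsilon_0$, $\ 0<s\le\kappa\epsilon$, $\ p^-=p-\epsilon$, $\ m=\epsilon^{-2}$, and $(a,a',b)=(\delta m,M_0m,Mm)$.
* **Microscopic:** $0<s\le\kappa\epsilon_0$, $\ p^-=0$, and $m=a=a'=b=1$.

A *bud* is a set $D$ of vertices of $K^+$, with $o\notin D$ and $|D|\le b$, such that:

1. exactly one edge of $\omega^+$, called the *stem*, joins $D$ to its complement;
2. the stem is not in $\omega^-$;
3. the endpoint of the stem in $D$, called the *tip*, lies in a blob with at least $a$ vertices.

The other endpoint of the stem is the *base*. The family of buds is determined by $(\omega^-,\omega^+)$.

In any spanning tree of $K^+$ rooted at $o$, a bud consists of its tip and the descendants of its tip. So any two buds are nested or disjoint. Every bud lies in a unique maximal bud, and the base of a maximal bud lies in no bud.

Let $N$ be the number of maximal buds whose base is in $K$. By (2.1), in every scheme,
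$$\mathbb P(N\ge1)\le\mathbb P(|K^+|\ge a)\le Cm^{-1/2}.\tag{3.1}$$

**Proposition 4.** *The constants $\delta,\kappa,M_0,M$ and $c_0>0$ can be chosen so that, in every scheme and for every real $k\ge1$,*
$$\mathbb P(|K|\ge km,\ N\le c_0k)\le Cm^{-1/2}e^{-c_0k}.$$

We will use the following form of the Chernoff bound, which follows by comparison with a binomial variable.

**(Ch)** Suppose trials are performed adaptively, and each succeeds with conditional probability at least $q$ given the past. Then the probability that at least $x$ trials are performed and fewer than $qx/2$ succeed is at most $e^{-qx/8}$.

### 3.2 The exploration

Fix orderings of $V$ and $E$. To *reveal a blob* means to find it by asking only whether $U_f\le p^-$, for edges $f$ touching it.

We construct finite vertex sets $A_0\subset A_1\subset\cdots$ in $K^+$, each a union of blobs. Let $\mathcal F_t$ be the information revealed by the end of step $t$. The construction preserves the following property.

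> Given $\mathcal F_t$, the labels of edges with both endpoints in $A_t$ are known. An edge with exactly one endpoint in $A_t$ either has a known label exceeding $p^+$, or is *pending*. Labels of pending edges are uniform on $(p^-,1]$, labels of edges not touching $A_t$ are uniform on $[0,1]$, and all these labels are independent.

First reveal the blob $A_0$ of $o$ and the labels inside it. Step $t\ge1$ is as follows.

1. Take the first pending edge $e=uv$ whose endpoint $u\in A_{t-1}$ is joined to $o$ by an $\omega$-open path inside $A_{t-1}$. If there is none, the exploration has *halted*: the step is not performed, and $A_t=A_{t-1}$.
2. Reveal $U_e$. If $U_e>p^+$, put $D_t=\emptyset$ and go to 4. Otherwise reveal the blob $B$ of $v$ and put $D_t=B$.
3. If $a\le|B|\le a'$, call the step a *test* and do the following. While $|D_t|\le b$ and some edge from $D_t$ to $V\setminus(A_{t-1}\cup D_t)$ has an unrevealed label, reveal the first such label. If it is at most $p^+$, reveal the blob at the other end and add it to $D_t$. The test is *complete* if it ends with $|D_t|\le b$.
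4. Put $A_t=A_{t-1}\cup D_t$ and reveal all remaining labels inside $A_t$.

Each newly revealed blob is conditionally distributed as a $p^-$-cluster in a subgraph of $G$. Each label revealed in 2 or 3 is at most $p^+$ with conditional probability
$$\beta=\frac{p^+-p^-}{1-p^-}.$$

Different steps use different edges $e$, and these edges touch $K$. Hence
$$t\le\Delta\min(|K|,|A_{t-1}|)\quad\text{whenever step $t$ is performed.}\tag{3.2}$$
So the exploration halts almost surely. When it halts, the explored set contains $K$.

Call a test *successful* if it is complete and $e$ is the only edge of $\omega^+$ between $A_{t-1}$ and $D_t$. In that case $D_t$ is a bud with base in $K$. The maximal bud containing it also has its base in $K$: either it equals $D_t$, or an $\omega$-open path from $o$ to $u$ crosses its stem. The sets $D_t$ are disjoint, so
$$N\ge\frac ab\cdot\#\{\text{successful tests}\}.\tag{3.3}$$

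### 3.3 Proof of Proposition 4

In a microscopic scheme, $A_0=\{o\}$, only tests add vertices, and each test adds at most two. Each test is successful with conditional probability at least $(1-p^+)^\Delta\ge c$. If $|K|\ge k$, there are at least $(k-1)/2$ tests. The result follows from (Ch) and (3.3).

Now take a mesoscopic scheme, so that $\beta\le2\epsilon/(1-p)\le1/2$. By (2.1) we may assume $k\ge4$. Put $X_t=|A_t\setminus A_{t-1}|/m$, and let $I_t$ be the indicator that step $t$ is a test.

**Step 1: choice of constants.** Let $B$ be a newly revealed blob and $x=|B|/m$. By Lemma 3,
$$\mathbb E[e^{\lambda x}-1;\,x<\delta]\le C\,\mathbb E[x\wedge\delta]\le C\sqrt\delta\,\epsilon,$$
$$\mathbb E[e^{\lambda x}-1;\,x>M_0]\le e^{-\lambda M_0}\,\mathbb E[e^{2\lambda x}-1]\le Ce^{-\lambda M_0}\epsilon.$$
Here $C$ does not depend on $\delta,M_0,M,\kappa$. Multiplying by $\beta$, we can fix $\delta$ small and $M_0$ large so that
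$$\mathbb E\big[(e^{\lambda X_t}-1)(1-I_t)\mid\mathcal F_{t-1}\big]\le\frac\lambda{4\Delta m}.\tag{3.4}$$

Next, condition on everything revealed when a test begins, including $B$. Consider the $\omega^+$-open edges from $B$ to $V\setminus(A_{t-1}\cup B)$. The set $D_t\setminus B$ is covered by the $\omega^+$-clusters of their outer endpoints in the graph with $A_{t-1}\cup B$ removed. If the test is incomplete, the sizes of these clusters sum to more than $y=(M-M_0)m$. Truncate each size at $y$ and apply Markov's inequality and (2.1). The test is incomplete with probability at most
$$\Delta M_0m\,\beta\cdot C(y^{-1/2}+s)\le CM_0\big((M-M_0)^{-1/2}+\kappa\big),$$
where $C$ does not depend on $M$ or $\kappa$. Fix $M$ large and $\kappa$ small so that
$$\text{each test is complete with conditional probability at least }1/2.\tag{3.5}$$

Part 3 of a test reveals at most $\Delta b$ labels, and $|D_t|\le b$ just before any blob is added. Summing over the blobs $B'$ added in part 3,
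$$e^{\lambda X_t}\le e^{\lambda M}\Big(1+\sum_{B'}\big(e^{\lambda|B'|/m}-1\big)\Big).$$
By (2.2), the conditional expectation of the right side is at most $e^{\lambda M}(1+\Delta b\beta\epsilon/\Lambda)\le e^{\lambda H}$, for a constant $H$. Also $\mathbb P(I_t=1\mid\mathcal F_{t-1})\le C\beta a^{-1/2}\le C/m$. Together with (3.4), these bounds give
$$\mathbb E\big[e^{\lambda(X_t-HI_t)}\mid\mathcal F_{t-1}\big]\le e^{\lambda/(4\Delta m)},\tag{3.6}$$
$$\mathbb E\big[e^{\lambda X_t}-1\mid\mathcal F_{t-1}\big]\le C/m.\tag{3.7}$$

**Step 2: the factor $m^{-1/2}$.** Let
$$\sigma=\inf\{t:|A_t|\ge m\},\qquad\tau=\inf\{t:|A_t|\ge km\}.$$
If $|K|\ge km$, both are finite. By (2.1), $\mathbb P(\sigma<\infty)\le\mathbb P(|K^+|\ge m)\le Cm^{-1/2}$.

Suppose $\sigma<\infty$ and $|A_\sigma|>km/2$. Then either $|A_0|>km/2$, or some performed step with $|A_{t-1}|<m$ has $X_t>k/2-1\ge1$. By (3.2), the expected number of performed steps with $|A_{t-1}|<m$ is at most $\Delta\,\mathbb E[|K|\wedge m]\le C\sqrt m$. So (2.2), (3.7) and Markov's inequality give
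$$\mathbb P(\sigma<\infty,\ |A_\sigma|>km/2)\le Cm^{-1/2}e^{-\lambda k/2}.$$

It therefore suffices to prove that, on the event $\{\sigma<\infty,\ |A_\sigma|\le km/2\}$,
$$\mathbb P(\tau<\infty,\ N\le ck\mid\mathcal F_\sigma)\le Ce^{-ck}.\tag{3.8}$$
For the rest of the proof we work on this event, condition on $\mathcal F_\sigma$, and count only steps $t$ with $\sigma<t\le\tau$.

**Step 3: there are many complete tests.** By (3.6), the process
$$\exp\Big(\lambda\sum_{\sigma<i\le t}\Big(X_i-HI_i-\frac1{4\Delta m}\Big)\Big),\qquad t\ge\sigma,$$
is a nonnegative supermartingale started at $1$. If $\tau<\infty$, then $\sum_{\sigma<i\le\tau}X_i\ge k/2$, and $\tau\le\Delta km$ by (3.2). If in addition there are at most $k/(8H)$ tests, the supermartingale reaches $e^{\lambda k/8}$. This has probability at most $e^{-\lambda k/8}$.

Put $c_1=1/(64H)$. By (3.5) and (Ch),
$$\mathbb P(\tau<\infty,\ \text{fewer than }2c_1k\text{ complete tests})\le Ce^{-ck}.\tag{3.9}$$

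**Step 4: few complete tests touch the past in many places.** Call a complete test at step $t$ *crowded* if at least $J/\epsilon$ vertices of $D_t$ are adjacent to $A_{t-1}$. We show that, for a large enough constant $J$,
$$\mathbb P(\text{at least }c_1k\text{ crowded tests})\le e^{-c_1k}.\tag{3.10}$$

Build a list $v_1,v_2,\dots$ as follows. At each time $t$ with $\sigma\le t<\tau$, append in order all unlisted vertices outside $A_t$ that are adjacent to $A_t$. The list never has more than $\Delta km$ entries. Say that $v_i$ is *captured* at step $t$ if it was listed by time $t-1$, step $t$ is a complete test, and $v_i\in D_t$.

Fix a set $S$ of $\ell$ positive integers. Let $E_S$ be the event that the vertices $v_i$, $i\in S$, all exist and are captured at distinct steps. Put $q=\sup_v\mathbb P_{p^+}(|K_v|\ge a)$, so that $q\le C\epsilon$. We claim that
$$\mathbb P(E_S)\le q^\ell.\tag{3.11}$$

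For finite $A,W\subset V$, let $\mathcal Q(A,W)$ be the following event: there are pairwise disjoint subsets of $V\setminus A$, one for each $v\in W$, such that the set for $v$ contains $v$, has at least $a$ vertices, and induces a connected subgraph of $\omega^+$. Let $Q(A,W)$ be its probability under product measure. Thus $Q(A,\emptyset)=1$, and $Q(A,W)=0$ if $W$ meets $A$. The event is increasing and depends on finitely many edges, none touching $A$. The BK inequality gives
$$Q(A,W\cup\{v\})\le q\,Q(A,W)\qquad(v\notin W).\tag{3.12}$$

Let $W_t$ be the set of those $v_i$, $i\in S$, that are listed but not captured by time $t$. Let $u_t$ be the number of $i\in S$ for which $v_i$ is not yet listed. Let $\mathcal G_t$ be the event that no two of the $v_i$, $i\in S$, have been captured at the same step by time $t$. Define
$$Y_t=\mathbf 1_{\mathcal G_t}\,q^{u_t}\,Q(A_t,W_t).$$
By (3.12), $Y_\sigma\le q^\ell$.

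Let $\sigma\le t<\tau$, and let $W'$ be $W_t$ with the vertices captured at step $t+1$ removed. Applying (3.12) to the newly listed vertices gives
$$Y_{t+1}\le q^{u_t}\mathbf 1_{\mathcal G_{t+1}}Q(A_{t+1},W')=q^{u_t}\,\mathbb P\big(\mathcal G_{t+1}\cap\mathcal Q(A_{t+1},W')\mid\mathcal F_{t+1}\big).$$
Moreover,
$$\mathcal G_{t+1}\cap\mathcal Q(A_{t+1},W')\subset\mathcal G_t\cap\mathcal Q(A_t,W_t).$$
Indeed, on $\mathcal G_{t+1}$ at most one vertex of $W_t$ is captured at step $t+1$. For that vertex we may use the set $D_{t+1}$. This set is $\omega^+$-connected, has at least $a$ vertices, and lies in $A_{t+1}\setminus A_t$, so it is disjoint from the sets used for $W'$.

It follows that $\mathbb E[Y_{t+1}\mid\mathcal F_t]\le Y_t$. So $Y_{t\wedge\tau}$ is a nonnegative supermartingale. On $E_S$ it is eventually equal to $1$. This proves (3.11).

A crowded test captures at least $J/\epsilon$ listed vertices. If there are at least $\ell=\lceil c_1k\rceil$ crowded tests, then $E_S$ occurs for at least $(J/\epsilon)^\ell$ sets $S$. By (3.11) and Markov's inequality, this has probability at most
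$$\binom{\lfloor\Delta km\rfloor}{\ell}\Big(\frac{q\epsilon}J\Big)^\ell\le\Big(\frac{e\Delta km\,q\epsilon}{J\ell}\Big)^\ell\le\Big(\frac C{c_1J}\Big)^\ell.$$
Choosing $J$ large proves (3.10).

**Step 5: conclusion.** Consider a complete test that is not crowded, just before part 4 of the step. There are at most $\Delta J/\epsilon$ edges between $A_{t-1}$ and $D_t$. Apart from $e$, each of them is either known to be $\omega^+$-closed or still has an independent uniform label on $(p^-,1]$. So the test is successful with conditional probability at least $(1-\beta)^{\Delta J/\epsilon}\ge c$.

By (3.9) and (3.10), outside an event of probability $Ce^{-ck}$, if $\tau<\infty$ then there are at least $c_1k$ such tests. Now (Ch) and (3.3) give (3.8). ∎

## 4. Analytic continuation

Fix a scheme. Let $\Sigma$ be the set of stems of maximal buds, and let $\mathcal H$ be the $\sigma$-field generated by $\omega^-$, $\omega^+$ and $\omega\setminus\Sigma$. The set $\Sigma\subset\omega^+\setminus\omega^-$ is determined by $(\omega^-,\omega^+)$. So, given $\mathcal H$, its edges are $\omega$-closed independently with probability
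$$r=\frac s{p^+-p^-},\qquad\text{and}\qquad \tfrac12 s\sqrt m\le r\le\tfrac12.\tag{4.1}$$

Let $K^0$ be the cluster of $o$ in $\omega\setminus\Sigma$. A self-avoiding open path from $o$ that enters a bud cannot leave it. Hence the base of a maximal bud lies in $K$ if and only if it lies in $K^0$. In particular, $N$ is $\mathcal H$-measurable and finite.

List the $N$ maximal buds with base in $K$. Let $b_i$ be the size of the cluster of the $i$th tip in $\omega\setminus\Sigma$, and let $\xi_i$ be the indicator that the $i$th stem is in $\omega$. Then
$$|K|=|K^0|+\sum_{i=1}^Nb_i\xi_i,\qquad a\le b_i\le b.\tag{4.2}$$
The $b_i$ and $K^0$ are $\mathcal H$-measurable. Given $\mathcal H$, the $\xi_i$ are independent Bernoulli$(1-r)$ variables.

A *bridge* of $\omega^+$ is an edge of $\omega^+$ that lies on no cycle of $\omega^+$. Define
$$\omega^*=\omega\cup\{\text{bridges of }\omega^+\}.$$
This configuration depends on $s$ but not on $p^-$. Every stem is a bridge, so $\omega^*$ is $\mathcal H$-measurable **in every scheme with the given value of $s$**.

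Let $F$ be a real measurable function of $\omega^*$ with $|F|\le1$, and put
$$g_F(w)=\mathbb E\big[F\,(1-e^{w|K|})\big],\qquad\operatorname{Re}w<0.$$
Since $|1-e^{w|K|}|\le\min(2,|w||K|)$, the bound (2.1) gives
$$|g_F(w)|\le C|w|^{1/2}\qquad(\operatorname{Re}w<0).\tag{4.3}$$

**Proposition 5.** *There are constants $\kappa_1,\kappa_2>0$ with the following property. If $0<|\theta|\le\pi$ and $0<s\le\kappa_1|\theta|^{1/2}$, then $g_F$ continues analytically to the rectangle*
$$\mathcal R=\big\{w:\ |\operatorname{Re}w|<2\kappa_2s|\theta|^{1/2},\ |\operatorname{Im}w-\theta|<|\theta|/2\big\},$$
*and $|g_F|\le C|\theta|^{1/2}$ there.*

*Proof.* Take $\kappa_1=\kappa\epsilon_0/2$. If $|\theta|\le\epsilon_0^2/M$, use the mesoscopic scheme with $\epsilon=(M|\theta|)^{1/2}$, for which $b=1/|\theta|$. Otherwise use the microscopic scheme. In both cases the constraint on $s$ is satisfied and $m\asymp1/|\theta|$. In both cases we also have
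$$1-\cos(\phi b_i)\ge c\qquad\text{whenever }|\phi-\theta|<|\theta|/2,$$
because $|\phi|b_i$ lies between a positive constant and $3\pi/2$.

Consider the random entire function
$$Z(w)=e^{w|K^0|}\prod_{j=1}^N\big(r+(1-r)e^{wb_j}\big).$$
By (4.2), $g_F(w)=\mathbb E[F(1-Z(w))]$ when $\operatorname{Re}w<0$. It suffices to prove that
$$\mathbb E\sup_{w\in\mathcal R}|1-Z(w)|\le Cm^{-1/2},\tag{4.4}$$
since the same formula then defines the continuation.

Write $w=\rho+i\phi\in\mathcal R$. By (4.1), for any given constant $c_3\in(0,1/M)$ we can choose $\kappa_2$ so that $|\rho|\le c_3r/m$ on $\mathcal R$. Then
$$
\begin{aligned}
|r+(1-r)e^{wb_j}|&\le|r+(1-r)e^{i\phi b_j}|+|e^{\rho b_j}-1|\\
&\le1-r(1-r)(1-\cos\phi b_j)+2c_3Mr\\
&\le1-c_2r,
\end{aligned}
$$
where $c_2>0$ is a fixed constant and $c_3$ is any sufficiently small constant. Since $|K^0|\le|K|$,
$$\sup_{\mathcal R}|Z|\le\exp\big(r\,(c_3|K|/m-c_2N)\big).\tag{4.5}$$
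We also require $c_3\le\min(c_0c_2,c_0)/2$.

Suppose $km\le|K|<(k+1)m$ for an integer $k\ge1$. If $N>c_0k$, the right side of (4.5) is at most $1$. In any case it is at most $e^{c_0(k+1)/2}$. Proposition 4 and (2.1) give
$$\mathbb E\Big[\sup_{\mathcal R}|1-Z|;\,|K|\ge m\Big]\le2\,\mathbb P(|K|\ge m)+Cm^{-1/2}\sum_{k\ge1}e^{-c_0k/2}\le Cm^{-1/2}.$$

Now suppose $|K|<m$. Then $|Z|\le C$ on $\mathcal R$, so by (3.1) the case $N\ge1$ contributes at most $Cm^{-1/2}$. If $N=0$, then $|1-Z(w)|=|1-e^{w|K|}|\le C|K|/m$. By (2.1) this case also contributes at most $Cm^{-1/2}$. This proves (4.4). ∎

If two of these rectangles intersect, their intersection is convex and meets the left half-plane. So the continuations agree. By the identity theorem they also retain the $2\pi i$-periodicity of $g_F$ at $\operatorname{Im}w=\pm\pi$.

For every integer $n\ge1$, Fourier inversion gives
$$\mathbb E[F;\,|K|=n]=-\frac1{2\pi i}\int_{\mathcal C} g_F(w)e^{-nw}\,dw\tag{4.6}$$
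when $\mathcal C$ is the segment from $-1-i\pi$ to $-1+i\pi$. By Cauchy's theorem and periodicity, we may replace $\mathcal C$ by any Lipschitz curve $\theta\mapsto\rho(\theta)+i\theta$, $|\theta|\le\pi$, with $\rho$ even, that lies in the union of the left half-plane and the rectangles.

## 5. Proof of Theorem 2

**(a)** Take $F=1$. Then $g_F=g$ does not depend on $s$, so for each $\theta$ we may apply Proposition 5 with $s=\kappa_1|\theta|^{1/2}$. Together with (4.3), this proves (a) with $c=\kappa_3:=\kappa_1\kappa_2$.

**(b)** Let $\mathcal C$ be the curve $\theta\mapsto\kappa_3|\theta|+i\theta$, $|\theta|\le\pi$. Formula (4.6) with $F=1$ holds for its translates to the left, and hence for $\mathcal C$ itself by bounded convergence. Applying $\nabla^j$ multiplies the integrand by $(1-e^{-w})^j$. Therefore
$$|\nabla^jP_n|\le C^{j+1}\int_0^\pi\theta^{j+1/2}e^{-\kappa_3n\theta}\,d\theta\le C_jn^{-3/2-j}.$$

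**(c)** With the same curve, define
$$f_n(x)=-\frac{n^{3/2}}{2\pi i}\int_{\mathcal C} g(w)e^{-nxw}\,dw.$$
This function is entire, and $f_n(k/n)=n^{3/2}P_k$ for integers $k\ge1$. In the sector $|\operatorname{Im}x|<\frac12\kappa_3\operatorname{Re}x$, we have $\operatorname{Re}(xw)\ge\frac12\kappa_3|\theta|\operatorname{Re}x$ for $w\in\mathcal C$. Hence, in this sector,
$$|f_n(x)|\le C(\operatorname{Re}x)^{-3/2}.\tag{5.1}$$

By Montel's theorem, every subsequence of $(f_n)$ has a further subsequence converging locally uniformly in the sector to an analytic function $f$. This function is nonnegative on $(0,\infty)$. Along that subsequence, Riemann sums give
$$\sqrt n\,\mathbb P(xn\le|K|\le yn)\longrightarrow\int_x^yf\qquad(0<x<y).\tag{5.2}$$

Under the hypothesis of (c), this forces $f(x)=\frac{\mathsf A}2x^{-3/2}$. So the whole sequence converges to this function, together with all derivatives. Finally,
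$$n^{3/2+j}\nabla^jP_n=(-1)^j\int_{[0,1]^j}f_n^{(j)}\Big(1+\frac{t_1+\dots+t_j}n\Big)\,dt\longrightarrow(-1)^jf^{(j)}(1),$$
which is (1.1).

**(d)** Every $P_n$ is positive. So, by (b), it suffices to show that $f(1)>0$ for every subsequential limit $f$. Limits in $n$ below are taken along the corresponding subsequence.

By (5.1) and the Aizenman–Barsky bound quoted in §1.4,
$$\int_0^\infty(1-e^{-x})f(x)\,dx=\lim\sqrt n\,\mathbb E[1-e^{-|K|/n}]>0.$$
So $f$ is not identically zero. Suppose that $f(1)=0$. Since $f$ is analytic and nonnegative, there are $c_f>0$ and an integer $l\ge3$ such that
$$\varphi(h):=\int_{1-h}^{1+h}f\sim c_fh^l\qquad(h\downarrow0).\tag{5.3}$$

Fix $R\ge2$ and then a small $h<1/(2R)$. For large $n$, use the mesoscopic scheme with $b=hn$ and $s=\kappa\epsilon$. Then $r=\kappa/(1+\kappa)$ is a constant.

Condition on $\mathcal H$ and put the $b_i$ in uniformly random order. Let $S_j$ be $|K^0|$ plus the sum of the first $j$ of them. By (4.2), $|K|$ has the same conditional law as $S_\Xi$, where $\Xi$ is an independent Binomial$(N,1-r)$ variable. The increments of $(S_j)$ lie in $[a,b]$.

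Put $T=\lceil Rb/a\rceil\le CR$. Call $j$ *central* if $|j-(1-r)N|\le\zeta N$. We have
$$\frac{\mathbb P(\Xi=j+1)}{\mathbb P(\Xi=j)}=\frac{(N-j)(1-r)}{(j+1)r}.$$
So we can choose $\zeta>0$ and $N_0$, depending on $R$, with the following property. If $N\ge N_0$, $j$ is central and $|j'-j|\le T$, then $0\le j'\le N$ and $\mathbb P(\Xi=j)\le2\,\mathbb P(\Xi=j')$.

At most $2T+1$ indices $j$ satisfy $|S_j-n|\le Rb$. For each central one, there is $j'$ with $|j'-j|\le T$ and $|S_{j'}-n|\le b$. Using Hoeffding's inequality for the non-central indices, we obtain, on $\{N\ge N_0\}$,
$$\mathbb P\big(\big||K|-n\big|\le Rb\mid\mathcal H\big)\le CR\;\mathbb P\big(\big||K|-n\big|\le b\mid\mathcal H\big)+2e^{-2\zeta^2N}.$$

Let $k=n/(2m)=M/(2h)$, with $h$ so small that $c_0k\ge N_0$. Integrate the last inequality over $\{N>c_0k\}$, using (3.1) for the error term. On $\{N\le c_0k\}$ use Proposition 4, noting that $n-Rb\ge km$. Multiply by $\sqrt n$ and apply (5.2). This gives
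$$\varphi(Rh)\le CR\,\varphi(h)+Ch^{-1/2}e^{-c_R/h},$$
where $c_R>0$ and $C$ does not depend on $R$. Divide by $\varphi(h)$ and let $h\downarrow0$. By (5.3), $R^l\le CR$. This is false for large $R$, so $f(1)>0$. ∎

## 6. Proof of Theorem 1

Part (a) follows from Theorem A and Theorem 2(c). For the other parts, let $n\ge\epsilon_0^{-2}$ and $0<\eta\le1$, and put
$$s=\eta n^{-1/2}.$$
Let $K^*$ be the cluster of the root in $\omega^*$. We show that the law of $K^*$ barely depends on the exact value of $|K|$, and that $K^*$ is geometrically close to $K$.

### 6.1 The enlarged cluster forgets the exact size

**Proposition 6.** *Assume (H). If $F$ is a real measurable function of $\omega^*$ with $|F|\le1$, then for integers $k$ with $n\le k\le2n$,*
$$\big|\mathbb E[F;\,|K|=k]-\mathbb E[F;\,|K|=n]\big|\le C\eta^{-5}(k-n)\,n^{-5/2}.$$

*Proof.* Use (4.6) with the curve $w=\rho(\theta)+i\theta$, where
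$$\rho(\theta)=\kappa_2s\big(|\theta|^{1/2}-s/\kappa_1\big)_+-1/n.$$
Where $|\theta|^{1/2}\le s/\kappa_1$, the curve lies in the left half-plane. Elsewhere Proposition 5 applies. The slope of $\rho$ is at most $\kappa_1\kappa_2/2$ in absolute value.

On the curve, $|w|\le C(|\theta|+1/n)$ and $|g_F(w)|\le C|w|^{1/2}$. Since $ns^2\le1$, we also have
$$|e^{-jw}|\le Ce^{-\kappa_2\eta\sqrt{n|\theta|}}\qquad(n\le j\le2n).$$
Taking a difference in $j$ inserts the factor $1-e^{-w}$ into (4.6). Hence
$$\big|\mathbb E[F;\,|K|=j]-\mathbb E[F;\,|K|=j+1]\big|\le C\int_0^\infty(\theta+1/n)^{3/2}e^{-\kappa_2\eta\sqrt{n\theta}}\,d\theta\le C\eta^{-5}n^{-5/2}.$$
Sum over $n\le j<k$. ∎

From now on we are in case (I) or (II), and constants may depend on the lattice. We have $P_n\ge cn^{-3/2}$. Applying Proposition 6 to $F$ and to the constant function $1$ gives
$$\Big|\mathbb E\big[F\bigm||K|=k\big]-\mathbb E\big[F\bigm||K|=n\big]\Big|\le C\eta^{-5}\,\frac{k-n}n\qquad(n\le k\le2n).\tag{6.1}$$

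### 6.2 The enlarged cluster is close to the original one

**Lemma 7.** *Condition on $K$, with $|K|\le2n$. With probability at least $1-C\eta^{1/2}$, the cluster $K^*$ is finite and*
$$\operatorname{dist}\big(\mathbf X_n(K),\mathbf X_n(K^*)\big)+\operatorname{dist}\big(\mathbf Y_n(K),\mathbf Y_n(K^*)\big)\le C\eta^{1/4}.$$

*Proof.* We explore $K^+$ in generations of $\omega$-clusters. Generation $0$ is $K$. To form generation $i$, examine in turn the edges leaving generation $i-1$. If the outer endpoint of the edge is still undiscovered, reveal whether the edge is in $\omega^+$. This has conditional probability $s/(1-p)$. If it is, reveal the $\omega$-cluster of that endpoint and place it in generation $i$. Call the edge and its endpoint the *entry edge* and *entry vertex* of the new cluster. Conditionally on the past, the new cluster is a $p_c$-cluster in a subgraph of the lattice.

Put $y_0=2n$ and $y_i=2^{-i}\eta n$ for $i\ge1$. Call generation $i\ge1$ *good* if both of the following hold:

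* it has at most $y_i$ vertices;
* each of its clusters lies within chemical distance $y_i^{1/2}$ and Euclidean distance $y_i^{1/4}$ of its entry vertex.

Suppose generation $i-1$ has at most $y_{i-1}$ vertices. Apply Markov's inequality and (2.1) to the cluster sizes truncated at $y_i$, and apply a union bound and (1.2) to the radii. Generation $i$ then fails to be good with conditional probability at most $Cs\,y_{i-1}y_i^{-1/2}$. These bounds sum to at most $C\eta^{1/2}$.

Assume that all generations are good. Then $|K^*|-|K|\le|K^+|-|K|\le\eta n$, and every nonempty generation has $y_i\ge1$.

Let $x\in K^*\setminus K$. Following entry edges, and geodesics within $\omega$-clusters, leads from $x$ to a vertex $x'\in K$. This path has length at most $\sum_{i\ge1}2y_i^{1/2}\le C(\eta n)^{1/2}$. Also $|x-x'|\le\sum_{i\ge1}(1+L)y_i^{1/4}\le C(\eta n)^{1/4}$.

We check that this path lies in $K^*$. Contract each $\omega$-cluster in the graph $K^+$ to a point. Since $x\in K^*$, the cluster of $x$ is joined to $K$ by a path consisting of bridges of the resulting multigraph. That path is the only self-avoiding path between its endpoints. It therefore coincides with the path of entry edges, so these edges belong to $\omega^*$.

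Every edge of $K^*$ that touches $K$ but is not an edge of $K$ is a bridge. So $K^*$ is obtained from $K$ by attaching disjoint connected graphs, each by a single edge. This changes neither chemical distances nor effective resistances between vertices of $K$. Thus $K$ embeds isometrically in $K^*$ for both metrics, with the same root.

Use this embedding, and recall that resistance is at most chemical distance. After rescaling, the added mass is at most $\eta$. Each added vertex $x$ is within intrinsic distance $C\eta^{1/2}$ and spatial distance $C\eta^{1/4}$ of the vertex $x'\in K$. Both distance bounds follow. ∎

### 6.3 Conclusion

Let $\mathbf Z$ stand for $\mathbf X$ or, in case (II), for $\mathbf Y$. Let $\Psi$ be a $1$-Lipschitz function on the corresponding metric space with $|\Psi|\le1$.

Fix $\alpha\in(0,1)$ and take $\eta=\alpha^{1/6}$. Apply (6.1) to $F=\Psi(\mathbf Z_n(K^*))$, defined to be $0$ when $K^*$ is infinite. Then use Lemma 7 under each of the two conditionings. For all integers $k$ with $n\le k\le(1+\alpha)n$, we obtain
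$$\Big|\mathbb E\big[\Psi(\mathbf Z_n(K))\bigm||K|=k\big]-\mathbb E\big[\Psi(\mathbf Z_n(K))\bigm||K|=n\big]\Big|\le C\big(\eta^{-5}\alpha+\eta^{1/4}\big)\le C\alpha^{1/24}.$$
By averaging over $k$, the same bound holds with the event $\{|K|=k\}$ replaced by $\{n\le|K|\le(1+\alpha)n\}$.

Total mass is a continuous function on both spaces, and $\mathsf W$ has no atoms. So Theorem A gives
$$\mathbb E\big[\Psi(\mathbf Z_n(K))\bigm|n\le|K|\le(1+\alpha)n\big]\longrightarrow\mathbb E\big[\Psi(\mathbf Z^{\mathsf W})\bigm|\mathsf W\le1+\alpha\big].$$
As $\alpha\to0$, the right side tends to $\mathbb E\,\Psi(\mathbf Z^1)$, because $t\mapsto\mathbf Z^t$ is continuous. Since $\alpha$ was arbitrary,
$$\mathbb E\big[\Psi(\mathbf Z_n(K))\bigm||K|=n\big]\longrightarrow\mathbb E\,\Psi(\mathbf Z^1).$$
Bounded Lipschitz functions determine weak convergence, so this proves (b) and (d).

For (c), let $\mu_n$ be the first component of $\mathbf X_n(K)$. The left side of (c) equals
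$$n^jP_n\;\mathbb E\Big[\prod_{l=1}^j\hat\mu_n(\mathbf k_l)\Bigm||K|=n\Big].$$
The product is a bounded continuous function on the space of probability measures. So (c) follows from (a) and (b). ∎
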